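# Gapped boundaries for commuting projector models and the Karoubi envelope of the edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every translation-invariant commuting projector Hamiltonian on the square lattice with local topological order has a gapped boundary. On a half-plane, one can add periodic commuting edge terms that leave a unique frustration-free state. No stabilizer, string-net or anyon structure is assumed. The proof takes Karoubi envelopes of the algebras of edge operators and shows that the associated ladder representations form a multi-fusion category. The edge term is an idempotent that cuts out an invertible object of this category.

## I. Introduction

A planar quantum memory has an edge, and the degrees of freedom living there must be gapped out before the memory can protect anything. For the toric code [1] this is done with rough and smooth boundaries [2]. For Levin–Wen models [3], Kitaev and Kong built boundaries from module categories [4]. In both cases the boundary is written down using the algebraic data from which the bulk was built.

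Some topological phases have no gapped boundary. A chiral central charge is one obstruction, and others survive when it vanishes [5]. In terms of anyons, the criterion is that the theory be a Drinfeld center [4, 6]. The known commuting projector models in two dimensions all pass this test, and it is widely expected that they must. This expectation underlies, for instance, the argument that certain three-dimensional quantum cellular automata are nontrivial [7].

The general problem is:

**Question 1:** Which two-dimensional topological phases are realized by commuting projector Hamiltonians?

The expected answer is the string-net phases. We do not prove that classification, but we settle the part of it that concerns the boundary:

**Question 2:** Does every translation-invariant commuting projector Hamiltonian with local topological order admit a gapped boundary?

The answer is yes (Theorem 3), and the boundary terms can themselves be taken to be commuting projectors.

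Several partial results are known. Kitaev showed that the energy current defining the chiral central charge vanishes for commuting Hamiltonians [8]. There are related results for the Hall conductance [9] and the modular commutator [10]. These exclude chirality but do not produce a boundary. Pauli stabilizer codes are treated by Haah for prime qudits [11] and by Ruba and Yang for composite ones [12]. Kim and Ranard convert states obeying the entanglement bootstrap axioms into string-nets, with a gapped boundary as a hypothesis [13].

The closest work in spirit is operator algebraic. Jones, Naaijkens, Penneys and Wallick attach a boundary algebra to a model satisfying additional axioms [14]. Hataishi, Jaklitsch, Jones and Yamashita obtain a half-line fusion category from an abstract spin chain, under generation and Haag duality assumptions [15]. We make none of these assumptions. To our knowledge, Question 2 was open for general commuting projectors.

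Our categorical language is close to that of Barter, Bridgeman and Jones [16]. They compute the stacking of two domain walls by forming a ladder category, following Morrison and Walker [17], and splitting its idempotents. We work along the edge of a model for which no fusion category is given in advance. Our junctions can be read as ladder representations whose rungs are objects in Karoubi envelopes of edge algebras, and the main work is to prove that these junctions have duals.

We borrow several ideas. The quotient by null operators is Haah's [18]. Lemma 8 adapts the partition argument of Bravyi, Poulin and Terhal [19]. The passage from expectations to duals is modelled on commuting squares and Ocneanu's connections in subfactor theory [20, 21].

In Section II we give definitions and state the theorem. In Section III we prove three lemmas about edge operators. In Section IV we construct the multi-fusion category and find an invertible object. In Section V we turn that object into a boundary. Section VI lists what remains open.

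## II. Preliminaries

Place a copy of $\mathbb C^q$ on each site of $\mathbb H=\mathbb Z\times\mathbb Z_{\ge0}$. Let $\mathfrak A$ be the algebra of operators of finite support, and let $\rho$ be translation by one column. A *plaquette* is a $2\times2$ set of sites.

**Definition 1.** A *half-plane model* is a $\rho$-invariant family of commuting projectors $h_\sigma$, one supported on each plaquette $\sigma\subset\mathbb H$, such that $\Pi_\Sigma=\prod_{\sigma\in\Sigma}h_\sigma$ is nonzero for every finite set $\Sigma$. It has *topological bulk* if, for every $O\in\mathfrak A$ supported in the rows $y\geq1$, there is a finite $\Sigma$ with $\Pi_\Sigma O\Pi_\Sigma\in\mathbb C\,\Pi_\Sigma$.

For a box $\Lambda$, we write $\Pi_\Lambda$ for the product over the plaquettes inside it.

Definition 1 covers Question 2. Take a translation-invariant, frustration-free, finite-range commuting projector Hamiltonian on $\mathbb Z^2$. Assume local topological order [22]: an operator supported in a square is compressed to a scalar by the terms within a fixed distance of that square. Group the sites into large cells, multiply the terms inside each plaquette of cells, and keep the plaquettes in $\mathbb H$. The result is a half-plane model with topological bulk.

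**Definition 2.** A *gapped boundary* is a projector $\beta\in\mathfrak A$ and a period $N\ge1$ with the following properties.

1. The projectors $\beta_t=\rho^{tN}(\beta)$, $t\in\mathbb Z$, commute with each other and with every $h_\sigma$.
2. Every finite product of the $h_\sigma$ and $\beta_t$ is nonzero.
3. For every $O\in\mathfrak A$, some such product $\Pi$ satisfies $\Pi O\Pi\in\mathbb C\,\Pi$.

The Hamiltonian $\sum(1-h_\sigma)+\sum(1-\beta_t)$ then has exactly one frustration-free state $\tau$. This state is pure, since the frustration-free states form a face. In its GNS representation the spectrum consists of integers and the zero-energy vector is unique, so the gap is at least $1$. If no term meets the supports of both $O$ and $O'$, then $\tau(OO')=\tau(O)\tau(O')$, by the argument for Eq. (1) below.

**Theorem 3.** *Every half-plane model with topological bulk has a gapped boundary.*

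Fix such a model for the rest of the paper.

**Definition 4 (edge algebra).** Let $\mathfrak A^c\subset\mathfrak A$ be the commutant of the $h_\sigma$. The *edge algebra* is
$$A=\mathfrak A^c/\{a: a\Pi_\Sigma=0\text{ for some finite }\Sigma\}.$$
For an interval $I\subset\mathbb Z$, let $A(I)$ consist of the classes with a representative supported in $I\times\mathbb Z_{\ge0}$. For $O\in\mathfrak A$, let $[O]\in A$ be the class of $\Pi_\Sigma O\Pi_\Sigma$, where $\Sigma$ contains every plaquette meeting the support of $O$.

The algebra $A$ is a nonzero union of finite-dimensional C\*-algebras, and the algebras of disjoint intervals commute. The map $O\mapsto[O]$ is unital, completely positive, and a bimodule map over $\mathfrak A^c$. Write $I^\circ$ for $I$ without its endpoints. If $O$ is supported in the columns $I^\circ$, then $[O]\in A(I)$.

We use two elementary facts. If no plaquette meets the supports of both $O$ and $O'$, then each $h_\sigma$ commutes with one of them, so
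$$\Pi_\Sigma\, OO'\,\Pi_\Sigma=\Pi_\Sigma\, O\,\Pi_\Sigma\, O'\,\Pi_\Sigma .\tag{1}$$
The normalized partial trace $\operatorname{ptr}$ over sites of total dimension $\delta$ is an average of $\delta^2$ unitary conjugations, one of them trivial. Hence
$$\operatorname{ptr}(X)\ge\delta^{-2}X\qquad\text{for }X\ge0.\tag{2}$$

**Definition 5 (Karoubi envelope).** Let $V$ be a finite-dimensional C\*-algebra. The objects of $\mathbf{Kar}(V)$ are the projections in matrix algebras over $V$. A morphism $v\to v'$ is a matrix $a$ with $a=v'av$. This is a semisimple C\*-category. Its simple objects are represented by the minimal projections of $V$, and each is a summand of the unit of $V$.

We quote two results.

**Proposition 6** ([23], Theorem 3.1). *An idempotent unital completely positive map $\Theta$ on a C\*-algebra satisfies*
$$\Theta(\Theta(a)b)=\Theta(\Theta(a)\Theta(b))=\Theta(a\Theta(b)).$$

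**Proposition 7.** *(i) A fusion category over $\mathbb C$ has, up to equivalence, finitely many semisimple module categories with a given number of simple objects* ([24], Corollary 2.35).

*(ii) Let $\bigoplus\mathcal M_{ij}$ be a multi-fusion category in which each $\mathcal M_{ii}$ is fusion and each $\mathcal M_{ij}$ is nonzero. Then*
$$\mathcal M_{jk}\simeq\mathcal M_{ji}\otimes_{\mathcal M_{ii}}\mathcal M_{ik}\simeq\mathbf{Fun}_{\mathcal M_{ii}}(\mathcal M_{ij},\mathcal M_{ik}),$$
*where an object of $\mathcal M_{jk}$ acts by right multiplication* ([25], Theorem 2.5.1, and [26], Proposition 3.5).

## III. The edge algebra

The first lemma is the only place where the topological bulk is used.

**Lemma 8.** *Let $I_1,\dots,I_\nu$ be disjoint subintervals of a finite interval $K$, and let $c$ be the number of points of $K$ outside $\bigcup_t I_t^\circ$. A family of mutually orthogonal nonzero projections in $A(K)$ that commute with every $A(I_t)$ has at most $q^{2c}$ members.*

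*Proof.* Let $g_1,\dots,g_n$ be such a family. Choose self-adjoint representatives $\tilde g_\alpha$ supported in a box $\Gamma=K\times[0,\ell]$ with $\ell\ge1$. Split $\Gamma$ into three parts:

- $\Gamma_1=\bigcup_t I_t^\circ\times[0,\ell-1]$;
- $\Gamma_2$, the remaining sites in the rows $y\ge1$;
- $\Gamma_3$, the remaining $c$ sites in row $0$.

If $O$ is supported in $\Gamma_1$, then by Eq. (1) the element $[O]$ lies in the algebra generated by the $A(I_t)$. So $g_\alpha[O]g_{\alpha'}=0$ for $\alpha\ne\alpha'$.

The operators on $\Gamma$ form a finite-dimensional space. We can therefore choose a box $\Lambda\supset\Gamma$ so large that $\Pi=\Pi_\Lambda$ has three properties. The $\tilde g_\alpha\Pi$ are mutually orthogonal nonzero projections. We have $\tilde g_\alpha\Pi O\Pi\tilde g_{\alpha'}=0$ for $O$ on $\Gamma_1$ and $\alpha\neq\alpha'$. Finally, $\Pi$ compresses every operator on $\Gamma_2$ to a scalar. Pick a unit vector $\psi_\alpha$ in the range of each $\tilde g_\alpha\Pi$.

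An operator $O'$ on $\Lambda\setminus\Gamma$ commutes with every $\tilde g_\alpha$, and no plaquette meets both $\Lambda\setminus\Gamma$ and $\Gamma_1$. By Eq. (1),
$$\langle\psi_\alpha|OO'|\psi_{\alpha'}\rangle=0\qquad(\alpha\ne\alpha')$$
for all such $O$ and $O'$. It follows that the reduced states $\varrho_\alpha$ of the $\psi_\alpha$ on $\Gamma_2\cup\Gamma_3$ have mutually orthogonal supports $S_\alpha$.

These states all have the same marginal $\varrho$ on $\Gamma_2$. By Eq. (2), $\varrho_\alpha\le q^c\,\varrho\otimes1$. Hence
$$n=\sum_\alpha\operatorname{Tr}(S_\alpha\varrho_\alpha)\le q^c\operatorname{Tr}(\varrho\otimes1)=q^{2c}.\qquad\blacksquare$$

Put $\kappa=q^8$. Taking $\nu=0,1,2$ gives the following.

- **(B0)** For a finite interval $K$, the algebra $A(K)$ is finite-dimensional.
- **(B1)** The category $\mathbf{Kar}\,A(K)$ has at most $\kappa$ simple objects.
- **(B2)** If $x\in A(I)$ and $y\in A(J)$ are minimal projections on adjacent intervals, then $xy$ is a sum of at most $\kappa$ minimal projections of $A(I\cup J)$.

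For (B2), use matrix units of $A(I)$ and $A(J)$ to embed $xy\,A(I\cup J)\,xy$ in the commutant of these two algebras.

By (B1), the algebra $A[k,\infty)$ has at most $2^\kappa$ ideals, because finitely many distinct ideals are already distinct in some $A[k,m)$. In particular, each nonzero ideal contains a minimal one.

The second lemma lets us trace out one side of a cut without leaving the edge algebra.

**Lemma 9.** *Let $i\le k$ and $k+2\le M$. There are a completely positive map $\Psi:A[i,M)\to A[k,M)$ and a number $\varepsilon>0$ such that*

*(a) $\Psi(A[i,m))\subset A[k,m)$ for $k+2\le m\le M$;*

*(b) $\Psi$ is a bimodule map over $A[k+2,M)$;*

*(c) $\Psi(a)\ge\varepsilon a$ for $a\ge0$.*

*The statement with left and right exchanged also holds.*

*Proof.* By (B0), there is an $\ell$ such that, for every interval $I\subset[i,M)$, each $a\in A(I)$ has a representative $\tilde a$ supported in $I\times[0,\ell]$. Choose a box $\Lambda\supset[i,M)\times[0,\ell]$ so large that $\Pi_\Lambda$ annihilates every representative of zero supported in $[i,M)\times[0,\ell]$. Then $a\mapsto\tilde a\Pi_\Lambda$ is a well-defined \*-homomorphism.

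Let $\operatorname{ptr}$ trace out the sites of $\Lambda$ in the columns $\le k$, and set
$$\Psi(a)=[\operatorname{ptr}(\tilde a\,\Pi_\Lambda)].$$
This map is completely positive, and Eq. (2) gives (c). An element of $A[k+2,M)$ has a representative that commutes with $\Pi_\Lambda$ and acts on untraced sites, which gives (b).

For (a), let $\Pi'$ be the product of the terms in $\Lambda$ that meet the traced columns. The other terms pass through $\operatorname{ptr}$ and have class $1$. So $\Psi(a)=[O]$ with $O=\operatorname{ptr}(\tilde a\Pi')$. If $a\in A[i,m)$, then $O$ is supported in the columns $[k+1,m)$. It also commutes with every term lying in the columns $\ge k+1$. Only plaquettes in the columns $k,k+1$ are needed to compress it, so $[O]\in A[k,m)$.

The same proof works with left and right exchanged. ∎

The edge may have several sectors, and some may be unable to repeat along it. The third lemma selects one that can.

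**Lemma 10.** *There are $n\ge2$ and a projection $e\in A[0,n)$ such that $eA[0,\infty)e$ is simple and $e\,\rho^n(e)\ne0$.*

*Proof.* Let $g\in A[i,k)$ be a nonzero projection. We claim that multiplication by $g$ is injective on some minimal ideal of $A[k,\infty)$.

The annihilator $\mathfrak a$ of $g$ in $A[k,\infty)$ is a proper ideal. Let $u$ be the unit of $\mathfrak a\cap A[k,k+2)$. For positive $w\in\mathfrak a$, the mirrored Lemma 9 gives $\Psi(w)\in A[k,k+2)$ with $g\Psi(w)=\Psi(gw)=0$ and $\Psi(w)\ge\varepsilon w$. Hence $w=uwu$. So $u$ is the unit of $\mathfrak a$, and it is central in $A[k,\infty)$. Any minimal ideal inside $(1-u)A[k,\infty)$ proves the claim.

Using the claim repeatedly, choose columns $k_1<k_2<\cdots$ with gaps at least $2$, minimal ideals $\mathfrak I_t$ of $A[k_t,\infty)$, and projections $g_t\in\mathfrak I_t\cap A[k_t,k_{t+1})$, such that $g_1\cdots g_t\ne0$ for all $t$.

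There are finitely many minimal ideals up to translation. So $\mathfrak I_{t'}=\rho^n(\mathfrak I_t)$ for some $t<t'$, with $n=k_{t'}-k_t$. Multiplication by $g_t$ is nonzero on $\mathfrak I_{t'}$, hence injective, and so $g_t\,\rho^n(g_t)\ne0$. A nonzero corner of a minimal ideal is simple. Take $e=\rho^{-k_t}(g_t)$. ∎

From now on we count in blocks of $n$ columns, and write
$$A_{im}=A[in,mn),\qquad e_i=\rho^{in}(e),\qquad B_{im}=e_iA_{im}e_i,\qquad B_i=\bigcup_m B_{im}.$$
Each $B_i$ is simple and unital. Multiplication by $e_i$ is nonzero on $B_{i+1}$, hence injective. By induction, $e_ie_{i+1}\cdots e_j\ne0$ for all $i<j$.

## IV. Computing the junctions between half-lines

Let $\mathcal S_{mm'}=\mathbf{Kar}(A_{mm'})$ and $\mathcal U_{im}=\mathbf{Kar}(B_{im})$. The algebras of adjacent intervals commute, so the Kronecker product of matrices defines an associative product $*$. In particular, there are functors
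$$*:\mathcal U_{im}\times\mathcal S_{mm'}\to\mathcal U_{im'}.$$
We write $Z$ for the direct sum of the simple objects of the relevant $\mathcal S_{mm'}$.

Number the simple objects of each $\mathcal U_{im}$. Color a triple $i<m<m'$ by the matrix whose $(y,u)$ entry is the multiplicity of $u$ in $y*Z$. By (B1) and (B2) there are finitely many colors. Ramsey's theorem gives an infinite set $T\subset\mathbb N$ on which this matrix is a constant square matrix $\Omega$. From now on, the levels $m,m'$ range over $T$.

All entries of $\Omega$ are positive. Indeed, $B_i$ is simple, so a minimal projection $y\in B_{im}$ generates $B_{im'}$ as an ideal when $m'$ is large. Let $\lambda$ be the Perron–Frobenius eigenvalue of $\Omega$, with positive eigenvectors $\Omega d=\lambda d$ and $r\Omega=\lambda r$.

### Half-lines and junctions

A *half-line* $\mathcal V$ is a family of \*-subalgebras $V_m\subset A_{im}$, given for a fixed $i$ and all large $m\in T$, with a common unit and with $V_mA_{mm'}\subset V_{m'}$. Put $\mathcal V_m=\mathbf{Kar}(V_m)$. Every simple object of $\mathcal V_{m'}$ is a summand of some $v*z$ with $v\in\mathcal V_m$ and $z\in\mathcal S_{mm'}$.

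We call $\mathcal V$ *regular* if its simple objects carry positive weights $d_m(v)$ and $r_m(v)$, taken from a finite set independent of $m$, such that
$$d_{m'}(v*Z)=\lambda\,d_m(v),\qquad r_m*Z=\lambda\,r_{m'}.\tag{3}$$
Here $d_m$ is extended additively and $r_m=\sum_vr_m(v)\,v$. Then $d_m(r_m)$ is constant, so the number of simple objects is bounded. For $i\in T$, the half-line $\mathcal U_i=(\mathcal U_{im})_m$ is regular, with weights $d$ and $r$.

A *lax junction* $F:\mathcal V\to\mathcal W$ consists of linear \*-functors $F_m:\mathcal V_m\to\mathcal W_m$, for all large $m$, together with natural isometries
$$\mu:F_m(v)*z\longrightarrow F_{m'}(v*z)$$
that are compatible with products of the objects $z$. It is a *junction* if $\mu$ is unitary for all large $m$. A morphism of junctions is a family of natural transformations, given for large $m$ and commuting with $\mu$. Families that agree for large $m$ are identified.

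This resembles the ladder construction of Ref. [16]. A pair of vertices $w'\to w*z$ and $v*z\to v'$ is a ladder with rung $z$. It acts through $\mu$ as a map $\operatorname{Hom}(w,Fv)\to\operatorname{Hom}(w',Fv')$. A junction is thus a representation of a ladder category, although our rungs have no duals.

For $i<k$ in $T$ and $x\in\mathcal U_{ik}$, there is a junction
$$L_x:\mathcal U_k\to\mathcal U_i,\qquad L_x(y)=x*y.$$
If a junction $H:\mathcal U_i\to\mathcal U_j$ is defined from level $k$ onward, then its maps $\mu$ give an isomorphism
$$H\circ L_x\cong L_{H(x)}.\tag{4}$$

The *multiplicities* of $F_m$ are the numbers $\dim\operatorname{Hom}(w,F_mv)$ with $v$ and $w$ simple.

**Lemma 11.** *A lax junction between regular half-lines is a junction if and only if its multiplicities are bounded.*

*Proof.* Put $|F_m|=d_m(F_m(r_m))$. By Eq. (3),
$$\lambda|F_m|=d_{m'}\big(F_m(r_m)*Z\big)\le d_{m'}\big(F_{m'}(r_m*Z)\big)=\lambda|F_{m'}|.$$
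Equality holds exactly when all the maps $\mu$ from level $m$ to level $m'$ are unitary. So $F$ is a junction exactly when $|F_m|$ is eventually constant. If the multiplicities are bounded, this nondecreasing sequence takes finitely many values. The converse holds because the weights are bounded below. ∎

A morphism is determined by its component at any level where it is defined. By Lemma 11, the junctions between two regular half-lines therefore form a semisimple C\*-category with finite-dimensional morphism spaces. The identity junction of $\mathcal U_i$ is simple, because all entries of $\Omega$ are positive.

An *adjoint* of $F$ is a junction $F^\dagger$ with a unit and counit satisfying the zigzag identities. Left and right adjoints agree because of the \*-operation. Junctions with adjoints are closed under composition, sums and summands [27]. If a nonzero $F$ has an adjoint and has target $\mathcal U_i$, then the identity is a summand of $FF^\dagger$. If it has source $\mathcal U_i$, then the identity is a summand of $F^\dagger F$.

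Many of our junctions are induced by compatible homomorphisms $V_m\to W_m$, sending the unit to a fixed projection $u$. In that case, evaluation at the unit identifies $\operatorname{End}(F)$ with the commutant of the image of $\bigcup V_m$ in $\bigcup uW_mu$.

### Adjoints

An *expectation* on a junction $F$ is a family of linear maps
$$E:\operatorname{Hom}(Fv,Fv')\to\operatorname{Hom}(v,v'),$$
given for large $m$, natural in $v$ and $v'$, and positive on each $\operatorname{End}(Fv)$. We require $E(a*1_z)=E(a)*1_z$, where $\mu$ is suppressed. If $F$ is induced by homomorphisms, then a compatible family of completely positive $V_m$-bimodule maps $uW_mu\to V_m$, applied entrywise, is an expectation.

**Lemma 12.** *Let $E$ be a nonzero expectation on a junction $F$ between regular half-lines. The support of $E$ is a nonzero projection $s\in\operatorname{End}(F)$, and the summand $sF$ has an adjoint.*

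*Proof.* Let $s_v$ be the support projection of $E$ on $\operatorname{End}(Fv)$. It is natural in $v$. Since $E((1-s_v)*1_z)=0$, we have $(1-s_v)*1_z\le1-s_{v*z}$. So $1-s$ cuts out a lax junction inside $F$. By Lemma 11, $s$ is an endomorphism of $F$. Replacing $F$ by $sF$, we may assume that $E$ is faithful.

Define
$$F_m^\dagger(w)=\bigoplus_{v\text{ simple}}v\otimes\operatorname{Hom}(F_mv,w),$$
using the inner product $\langle a,b\rangle=E(a^*b)$. This is a \*-functor, right adjoint to $F_m$. The mates $\hat a:v\to F^\dagger w$ of morphisms $a:Fv\to w$ satisfy $\hat a^*\hat b=E(a^*b)$.

Let $\epsilon:FF^\dagger w\to w$ be the counit, so that $\hat\epsilon=1$. The usual module structure on a right adjoint is the mate $\mu:F^\dagger(w)*z\to F^\dagger(w*z)$ of $\epsilon*1_z$. The unit and counit commute with this structure. We compute
$$\mu^*\mu=E(\epsilon^*\epsilon*1_z)=E(\epsilon^*\epsilon)*1_z=1.$$
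So $F^\dagger$ is a lax junction. Its multiplicities are those of $F$, transposed, and Lemma 11 shows that it is a junction. ∎

The maps of Lemma 9 are not expectations, since they land in a slightly larger algebra than the one over which they are bimodular. The next proof closes this gap by passing to an intermediate half-line.

**Proposition 13.** *For $i<k$ in $T$ and $x\in\mathcal U_{ik}$, the junction $L_x$ has an adjoint.*

*Proof.* Translate $T$ so that $k=0$. It is enough to treat $L=L_{e_i}$, since every $x$ is a summand of a multiple of $e_i$.

*Step 1: an idempotent map.* Put $f=e_0e_1e_2$ and $R_m=fA_{0m}f$ for $m\ge3$. For large $M$, take $\Psi:A_{0M}\to A_{1M}$ from Lemma 9, with the cut at the start of block $1$. It is a bimodule map over $A_{2M}$.

The element
$$\Delta=f\Psi(f)f=f\,\Psi(e_0e_1)\,f$$
lies in $e_0B_{12}e_2$ and satisfies $\Delta\ge\varepsilon f$. So it is invertible in the corner cut out by $f$, and it commutes with $B_2$. The formula
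$$\Phi_M(a)=\Delta^{-1/2}\Psi(a)\Delta^{-1/2}$$
defines a unital completely positive map on $R_M$. It sends $R_m$ into $R_m\cap e_0B_{1m}$ and fixes $e_0e_1B_{2m}$ pointwise, for $3\le m\le M$.

Each $R_m$ is finite-dimensional. So a subsequence of the $\Phi_M$ converges pointwise to a map $\Phi$ on $\bigcup R_m$ with the same properties. The averages of the powers of $\Phi$ converge on each $R_m$ to an idempotent map $\Theta$, again with the same properties.

Let $D_m$ be the algebra generated by $\Theta(R_m)$, and put $D=\bigcup D_m$. Then
$$e_0e_1B_{2m}\subset D_m\subset R_m\cap e_0B_{1m},\tag{5}$$
so the $D_m$ form a half-line $\mathcal D$ with unit $f$.

*Step 2: $\mathcal D$ is regular.* Inclusion induces a junction $P:\mathcal D\to\mathcal U_0$. For a fixed $l\in T$ with $l\ge3$, multiplication by $f$ induces a junction $G:\mathcal U_l\to\mathcal D$. Give $\mathcal D$ the weights $d\circ P$ and $G(r)$. They satisfy Eq. (3), and the first is positive.

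The projection $e_2e_l$ generates the simple algebra $B_2$ as an ideal. By Eq. (5), $fe_l$ generates $D_m$ as an ideal for large $m$, so the second weight is positive too. The pairing $d(PG(r))$ is constant, so both weights are bounded. They are nonnegative integer combinations of the entries of $d$ and $r$ respectively, and hence lie in a finite set.

*Step 3: an expectation on $P$.* By Proposition 6 and induction on the length of a product,
$$\Theta(ba)=\Theta(b\,\Theta(a)),\qquad \Theta(ab)=\Theta(\Theta(a)\,b)\qquad(a\in R_m,\ b\in D_m).$$
So $J_m=D_m\cap\ker\Theta$ is an ideal of $D_m$, and $\Theta$ is a $D_m$-bimodule map modulo $J_m$.

Write the unit of $J_m$ as $f-\zeta_m$. These central projections increase with $m$, so they cut out a lax junction inside the identity of $\mathcal D$. By Lemma 11, $\zeta_m$ is eventually a constant projection $\zeta$. It is nonzero because $\Theta(f)=f$.

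Thus $E=\zeta\Theta$ gives a nonzero expectation on $P$. By Lemma 12, its support is a projection $s\le f$ commuting with $D$, and $P_0=sP$ has an adjoint. For each large $m$, the map $E$ is faithful on $sR_ms$ and satisfies $E(a)=E(sas)$.

*Step 4: extending to the left.* A nonzero summand of $LP_0$ is given by a nonzero projection $g\le e_is$ that lies in some $B_{im_0}$ and commutes with $D$. For large $M$, take $\Psi:A_{iM}\to A_{0M}$ from Lemma 9, now with the cut at the start of block $0$. Define
$$E_M(a)=E\big(f\Psi(a)f\big),\qquad a\in gB_{iM}g.$$
This map is completely positive and sends $gB_{im}g$ into $D_m$ for $m_0\le m\le M$, after enlarging $m_0$ if necessary.

It is also a $D_M$-bimodule map. By Eq. (5), an element of $D_M$ has the form $b=e_0b'$ with $b'\in B_{1M}$. We have $ab=ab'$ and $b'f=b=fb$. Since $\Psi$ is a bimodule map over $A_{1M}$,
$$f\Psi(ab)f=f\Psi(a)b'f=f\Psi(a)f\,b,$$
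and similarly on the left.

Finally, $s\Psi(g)s\ge\varepsilon g$, so $E_M(g)\neq0$. Rescale $E_M$ so that $\|E_M\|=\|E_M(g)\|=1$. All the elements $E_M(g)$ lie in the finite-dimensional algebra $D_{m_0}$. A subsequence of the $E_M$ therefore converges pointwise to a nonzero expectation on the summand $g$.

By Lemma 12, every nonzero summand of $LP_0$ contains a nonzero summand with an adjoint. Hence $LP_0$ has an adjoint. So does $L$, which is a summand of $(LP_0)P_0^\dagger$. ∎

### An invertible junction

For $i,j\in T$, let $\mathcal M_{ij}$ be the category of junctions $\mathcal U_j\to\mathcal U_i$.

**Proposition 14.** *Each $\mathcal M_{ij}$ is nonzero and has at most $\kappa^5$ simple objects, and all its objects have adjoints.*

*Proof.* For $i<j$, the junction $L_{e_i}$ and its adjoint are nonzero, since $e_ie_j\ne0$. Also $\mathcal M_{ii}$ contains the identity.

Take finitely many pairwise non-isomorphic simple objects $H_\alpha\in\mathcal M_{ij}$. Choose $k\in T$ so large that all are defined from level $k$ onward, and choose a simple $x\in\mathcal U_{jk}$ with $L_x\neq0$. By Eq. (4), $H_\alpha$ is a summand of
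$$H_\alpha L_xL_x^\dagger\cong L_{H_\alpha(x)}L_x^\dagger .$$
By Proposition 13, it has an adjoint.

Moreover, every $H_\alpha$ is a summand of $L_YL_x^\dagger$, where $Y$ is the sum of the simple objects of $\mathcal U_{ik}$. By (B1) and (B2), the multiplicities of $L_x$ add up to at most $\kappa^2$, and those of $L_Y$ to at most $\kappa^3$. So there are at most $\kappa^5$ objects $H_\alpha$. ∎

Thus, over any finite subset of $T$, the sum $\bigoplus\mathcal M_{ij}$ is a multi-fusion category. Each $\mathcal M_{ij}$ is a domain wall between the fusion categories $\mathcal M_{ii}$ and $\mathcal M_{jj}$, and these walls stack by the relative tensor product.

**Proposition 15.** *There are $j<k$ and a projection $p\in B_j$, with $p\le e_k$ and commuting with $B_k$, such that*
$$B_k\longrightarrow pB_jp,\qquad b\longmapsto pb$$
*is an isomorphism.*

*Proof.* Fix $i\in T$. By Propositions 7(i) and 14, there is an infinite set $T'\subset T\setminus\{i\}$ such that the $\mathcal M_{ii}$-module categories $\mathcal M_{ij}$, $j\in T'$, are all equivalent.

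Fix $j\in T'$ and representatives of the simple objects of $\mathcal M_{jj}$. Choose $k>j$ in $T'$ so large that these representatives are all defined from level $k$ onward. By Proposition 7(ii), an equivalence $\mathcal M_{ij}\simeq\mathcal M_{ik}$ and its inverse are given by mutually inverse junctions. Let $Q\in\mathcal M_{jk}$ be the first of them.

Choose $x\in\mathcal U_{jk}$ with $L_x\ne0$. Then $Q$ is a summand of $(QL_x^\dagger)L_x$. The junction $QL_x^\dagger\in\mathcal M_{jj}$ is isomorphic to a sum $H$ of the chosen representatives. By Eq. (4), $Q$ is a summand of $L_{H(x)}$. An invertible junction $\mathcal U_k\to\mathcal U_j$ is simple, so $Q$ is a summand of $L_{x'}$ for a minimal projection $x'\in B_{jk}$.

This summand is given by a projection $p\le x'e_k$ in $B_j$ that commutes with $B_k$. Since $Q$ is invertible, $Q_m$ is fully faithful for large $m$. On the endomorphisms of $e_k$, this says that $b\mapsto pb$ is an isomorphism $B_{km}\to pB_{jm}p$. ∎

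## V. The gapped boundary

*Proof of Theorem 3.* Translate so that $j=0$ in Proposition 15. Put $N=kn$ and $p_t=\rho^{tN}(p)$.

The projection $p_0$ commutes with $B_{tk}$ for every $t\ge1$. For $t=1$ this is part of Proposition 15. For $t>1$ and $b\in B_{tk}$, use $p_0=p_0e_k=e_kp_0$ and $e_kb=be_k\in B_k$. In particular, all the $p_t$ commute.

Let $\pi_t=p_0p_1\cdots p_{t-1}$. Since $p_t\in B_{tk}$, Proposition 15 and induction show that
$$B_{tk}\longrightarrow\pi_tB_0\pi_t,\qquad b\longmapsto\pi_tb$$
is an isomorphism. So $\pi_t\ne0$, and $\pi_tB_0\pi_t$ is simple and unital.

Now let $a\in A_{0,tk}$. Both $a$ and $\pi_t$ commute with $B_{tk}$. Hence $\pi_ta\pi_t$ is central in $\pi_tB_0\pi_t$, and
$$\pi_t\,a\,\pi_t\in\mathbb C\,\pi_t.\tag{6}$$
By periodicity, every element of $A$ is compressed to a scalar by a finite product of the $p_t$.

It remains to lift $p$ to the spin system. Choose a self-adjoint representative $\tilde p\in\mathfrak A^c$. Only finitely many translates $\rho^{tN}(\tilde p)$ overlap it. Choose a finite $\Sigma$ such that $\Pi_\Sigma$ annihilates $\tilde p^2-\tilde p$ and the commutators of $\tilde p$ with these translates. Put
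$$\beta=\tilde p\,\Pi_\Sigma .$$
The $\beta_t$ are projectors that commute with each other and with every $h_\sigma$. Their classes are the $p_t$. Finite products of the $p_t$ are nonzero in $A$, which is property 2 of Definition 2. For $O\in\mathfrak A$, apply Eq. (6) to a translate of $[O]$. An identity in $A$ holds in $\mathfrak A^c$ after multiplication by finitely many $h_\sigma$, and this gives property 3. ∎

**Example V.1 (Levin–Wen models).** For a Levin–Wen model with fusion category $\mathcal C$, the boundary algebra of an interval $I$ is $\operatorname{End}(Y^{\otimes|I|})$, where $Y$ is the sum of the simple objects [14]. Its Karoubi envelope is $\mathcal C$, and $*$ is the tensor product. The junction $L_{\mathbf 1}$ is invertible, and the projection onto the unit summand of $Y$ gives the usual smooth boundary. The proof above finds a replacement for this unit summand when no category is given.

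The theorem also applies to domain walls.

**Corollary 16.** *Let two half-plane models with topological bulk occupy the upper and lower half-planes. Couple them along the dividing line by any periodic finite-range projectors, such that the whole family is commuting and frustration-free. Then further periodic commuting terms along the line leave a unique frustration-free state.*

*Proof.* Fold the plane and group sites into cells, so that the coupling terms belong to the bottom plaquettes. This gives a half-plane model. By Eq. (1), applied to the unfolded terms, it has topological bulk. Apply Theorem 3. ∎

## VI. Conclusions

We have shown that a translation-invariant commuting projector model with local topological order always has a gapped boundary, and that the boundary can be made of commuting projectors. Along the way we extracted a fusion category $\mathcal M_{ii}$ from the Hamiltonian alone. The bulk entered only through Lemma 8, and translation invariance was needed only along the edge.

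Three things are not proved here. First, we expect the bulk anyons to form the Drinfeld center of $\mathcal M_{ii}$, but we have not constructed this equivalence. Second, the argument gives no bound on the period or range of the edge terms, nor on the size of the product needed in property 3 of Definition 2. Third, we have not verified the entropic boundary axioms used by Kim and Ranard [13]. Doing so for states obeying their bulk axioms would remove the boundary hypothesis from their classification, and would answer Question 1 for that class of states.
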